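\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\'et}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
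\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}

\begin{document}

\title[Fundamental Groups of Smooth Proper Rigid Spaces]{Finitely Presented Groups as \'Etale Fundamental Groups of Smooth Proper Rigid Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a non-archimedean analogue of a theorem of Taubes: the profinite completion of any finitely presented group $G$ is the geometric \'etale fundamental group of a smooth proper rigid-analytic space over $\Q_p$, or over any non-archimedean field of characteristic $0$. The space has dimension $80$, and its geometric tempered fundamental group is $G$ itself.
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper is concerned with the question of which groups occur as fundamental groups of smooth proper rigid-analytic spaces. \medskip

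Over the complex numbers there is a sharp contrast. The fundamental group of a compact K\"ahler manifold obeys many restrictions \cite{ABCKT}; for instance, all its subgroups of finite index have even first Betti number. On the other hand, Taubes \cite{Taubes} proved that {\it every} finitely presented group is the fundamental group of a compact complex manifold. \smallskip

It is not clear a priori on which side the $p$-adic theory should fall. A smooth proper rigid space over $\C_p$ always has a degenerate Hodge--de Rham spectral sequence \cite{Scholze}, as a K\"ahler manifold does, but it can violate Hodge symmetry and formality \cite{PZ}. Its \'etale fundamental group is expected to be topologically finitely generated, and perhaps finitely presented \cite[\textsection 1]{AHLS}. We treat the realization problem, and show that no restriction of K\"ahler type survives: the profinite completion of every finitely presented group occurs. \smallskip

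We stress that one has to control {\it all} finite \'etale coverings, and not only the topology of the Berkovich space. A Tate curve, for example, has topological fundamental group $\Z$ and geometric \'etale fundamental group $\wh\Z^2$. In the spaces that we construct, every finite \'etale covering is topological.

\subsubsection{The Construction}
The model for our spaces is the toric description of hyperbolic Inoue surfaces (see \cite{Inoue} and \cite[\textsection 4.1]{Oda}).

\begin{exmpl}\label{ex:inoue}
Let $\Gamma\simeq \Z$ be generated by a matrix in $\SL_2(\Z)$ with eigenvalues $\epsilon>1$ and $\epsilon^{-1}$, and let $(x,y)$ be eigencoordinates on $\R^2$. The group $\Gamma$ acts properly on the half-plane $Y=\{x>0\}$, and cocompactly on the region $\{x|y|\leq 1\}\subset Y$. The two ends of $Y/\Gamma$ can be closed up by a $\Gamma$-invariant fan on $Y\setminus\{y=0\}$. Consequently, the preimage of $Y$ under tropicalization $\mathbf G_m^{2,\an}\to\R^2$ has a toric partial compactification whose quotient by $\Gamma$ is proper.
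\end{exmpl}

We isolate what makes this work in the notion of a {\it radial manifold} (Definition~\ref{defn:radial}). It is essential that a radial manifold is only required to be immersed in $\R^n$. We also allow $\Gamma$ to have fixed points, at the cost of a quotient by a finite group and a resolution of singularities. These operations kill the elements with fixed points. By a theorem of Panov and Petrunin \cite{PP}, any finitely presented group is obtained by killing the torsion in a subgroup of finite index of one hyperbolic reflection group $\Gamma_{12}$.

\subsubsection{The Main Difficulty}
It remains to find a radial manifold for $\Gamma_{12}$. The natural cone on which $\Gamma_{12}$ acts has an end at the origin, which no fan can close up. In Example~\ref{ex:inoue} such an end is absent because the group itself undoes the dilations of the axis $\{y=0\}$. But the infinite cyclic group that does this survives in the fundamental group. \smallskip

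We undo the dilations by a flow on a compact quotient of $\SL_2(\C)^3$ instead. The auxiliary lattice is then generated by involutions with fixed points, so it disappears from the fundamental group. This requires a rather special unstable vector, which we find in $\C^2\otimes\C^2\otimes\Sym^2\C^2$ (see Lemma~\ref{lemma:slice}).

\subsubsection{Wild Ramification}
The second difficulty has no complex counterpart. Our spaces are glued from polyannuli, which have many wildly ramified coverings in mixed characteristic. We rule these out by showing that each point lies arbitrarily deep inside a polydisc that maps to our space. A covering of given degree splits sufficiently deep inside any polydisc, by a form of a theorem of Dwork--Robba \cite{DR} and L\"utkebohmert \cite{Lut}. We prove the version that we need in Appendix~\ref{appendix}.

\subsection{Comparison with earlier work}
As far as we know, the non-K\"ahler fundamental groups in the rigid-analytic literature come from particular families, such as Hopf and Kodaira surfaces \cite{Ueno, Voskuil, PZ}. The general results that we know of are finiteness theorems: for \'etale cohomology \cite{Scholze}, and for the tame fundamental group \cite{AHLS}. \medskip

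Both the proof of Taubes and the later proof of Panov--Petrunin \cite{PP} use twistor spaces of real $4$-manifolds or orbifolds, which we do not have over a $p$-adic field. From \cite{PP} we take the group-theoretic statement (Theorem~\ref{thm:PP}), and the idea of killing torsion by resolving an orbifold; see also \cite[\textsection 7]{Kollar}. \medskip

Infinite invariant fans were used by Tsuchihashi \cite{Tsuchihashi} and Sankaran \cite{Sankaran} to generalize cusp singularities and Inoue surfaces to higher dimensions. Building a rigid space over an integral affine manifold is the idea of \cite{KS}. A radial manifold is in particular radiant in the sense of \cite{FGH}. Radiant manifolds whose radial flow has no cross-section go back to Fried (see \cite{Choi} for this circle of questions). The slice in Section~\ref{section:example} imitates Slodowy's slices and their contracting action \cite{Slodowy}. Finally, we use Zavyalov's results \cite{Zav} on finite quotients of rigid spaces, and Temkin's resolution of singularities \cite{Tem12}.

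\subsection{Our results}
Let $K$ be a complete non-archimedean field of characteristic $0$ with non-trivial valuation, and $C$ any complete algebraically closed extension of $K$. We write $\pi_1^{\et}$ for the profinite group that classifies finite \'etale coverings, $\pi_1^{\mathrm{top}}$ for the fundamental group of the Berkovich space, and $\pi_1^{\mathrm{temp}}$ for the tempered fundamental group of \cite[III.2]{Andre}.

\begin{thm}\label{thm:intro-main}(Theorem~\ref{thm:main})
Let $G$ be a finitely presented group and $n\geq 80$. There is a smooth, proper, geometrically connected rigid $K$-space $X$ of dimension $n$ such that:
\begin{enumerate}
\item $\pi_1^{\et}(X_C)$ is isomorphic to the profinite completion $\wh G$.
\item Every finite \'etale covering of $X_C$ is topological and is defined over $K$.
\item $\pi_1^{\mathrm{temp}}(X_C)\simeq\pi_1^{\mathrm{top}}(X_C)\simeq G$.
\end{enumerate}
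\end{thm}

For instance, all free profinite groups of finite rank and all the groups $\wh\Z^r$ occur over $\Q_p$. Theorem~\ref{thm:intro-main} is a combination of the following two statements. For a group $\Gamma$ acting on $Y$, we denote by $\Gamma_f$ the normal subgroup generated by the elements that have a fixed point in $Y$.

\begin{thm}(Theorem~\ref{thm:coverings})
A simply connected radial $\Gamma$-manifold of dimension $n$ gives rise to a smooth proper rigid $K$-space $X$ of dimension $n$ that has the properties of Theorem~\ref{thm:intro-main} for the group $\Gamma/\Gamma_f$.
\end{thm}

\begin{thm}(Theorem~\ref{thm:example} and Theorem~\ref{thm:PP})
For any finitely presented group $G$, there are a group $\Gamma$ and a simply connected radial $\Gamma$-manifold of dimension $80$ such that $\Gamma/\Gamma_f\simeq G$.
\end{thm}

\begin{rmk}
Taubes obtains threefolds, and we do not know the smallest possible dimension in Theorem~\ref{thm:intro-main}. Nor do we know whether the theorem holds in characteristic $p$. Both resolution of singularities and Appendix~\ref{appendix} use characteristic $0$.
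\end{rmk}

\section{Rigid Spaces Attached to Radial Manifolds}\label{section:construction}

In this section we define radial manifolds and attach a smooth proper rigid space to each of them. We first compactify the manifold by means of a fan, and then lift the compactification through tropicalization.

\subsection{The Setup}
The fields $K$ and $C$ are as in the introduction. We regard rigid spaces as Hausdorff strictly analytic Berkovich spaces. For compact spaces, the passage to rigid or adic spaces respects finite \'etale coverings, separatedness and properness (see \cite[\textsection 1.6]{Ber93}, \cite[\textsection 8.3]{Huber} and \cite[\textsection 4]{Tem00}). Smoothness is meant in the sense of rigid geometry, so a closed polydisc is smooth. \smallskip

A {\it topological covering} is a covering of the underlying topological space, with its induced analytic structure. A connected normal space remains connected after removing a nowhere dense analytic subset \cite[\textsection 3.3]{Ber90}. Therefore restriction to a dense Zariski open subset of a smooth space is fully faithful, both on finite \'etale and on topological coverings. \smallskip

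Let $N$ be a lattice of rank $n$, and $V\coloneqq N\otimes\R$. Let $\Gamma$ be a discrete group that has a torsion-free subgroup of finite index and acts linearly on $N$. No action of $\Gamma$ below is assumed to be faithful.

\begin{defn}\label{defn:radial}
A {\it radial $\Gamma$-manifold} is a connected manifold $Y$ with a proper action of $\Gamma$, together with:
\begin{enumerate}
\item a $\Gamma$-equivariant local homeomorphism $\delta\colon Y\to V\setminus\{0\}$;
\item a continuous action $(\varphi_t)$ of $\R_{>0}$ that commutes with $\Gamma$ and satisfies $\delta\circ\varphi_t=t\delta$;
\item a continuous $\Gamma$-invariant function $\nu\colon Y\to[0,\infty)$ with $\nu\circ\varphi_t=t\nu$, such that $\{\nu\leq 1\}/\Gamma$ is compact and $Y_+\coloneqq\{\nu>0\}$ is dense in $Y$.
\end{enumerate}
\end{defn}

In Example~\ref{ex:inoue} one takes $\nu=\sqrt{x|y|}$. From now until the end of Section~\ref{section:coverings}, $Y$ is a fixed radial $\Gamma$-manifold. Note that $Y_+\simeq\{\nu=1\}\times\R_{>0}$, and that $\Gamma$ acts cocompactly on $\{\nu=1\}$ and on every set $\{\nu\leq R\}$.

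\begin{defn}
A {\it chart} of $Y$ is a pair $(\Omega,j)$, where $\Omega\subset V\setminus\{0\}$ is an open convex cone and $j\colon\Omega\to Y$ is a continuous section of $\delta$ with $j(tv)=\varphi_t(j(v))$.
\end{defn}

The map $j$ is an open embedding. Every $y\in Y$ lies in the image of a chart: take a small convex neighborhood of $\delta(y)$ in an affine hyperplane that misses $0$, lift it through $y$, and extend the lift using $\varphi$.

\subsection{Invariant Fans}

\begin{defn}
A {\it cone in $Y_+$} is a subset of $Y_+$ of the form $j(\sigma\setminus\{0\})$, where $(\Omega,j)$ is a chart and $\sigma\neq 0$ is a rational polyhedral cone with $\sigma\setminus\{0\}\subset\Omega$. A {\it fan on $Y_+$} is a locally finite set of cones that covers $Y_+$ and is closed under taking non-zero faces, such that any two of its cones are disjoint or meet in a common face.
\end{defn}

We use $\delta$ to speak of faces of a cone and of linear functions on it. If two cones $\sigma,\sigma'$ in $Y_+$ meet, then $\delta$ maps $\sigma\cap\sigma'$ onto $\delta(\sigma)\cap\delta(\sigma')$. Indeed, two sections of $\delta$ over a convex set that agree at one point agree everywhere.

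\begin{lemma}\label{lemma:fan}
There is a $\Gamma$-invariant simplicial fan $\Sigma$ on $Y_+$.
\end{lemma}
\begin{proof}
{\it Step 1. An equivariant piecewise linear embedding}: By cocompactness, there are finitely many $n$-dimensional simplicial cones in $Y_+$ such that the interiors of their $\Gamma$-translates cover $Y_+$. We index these translates $\sigma_a$ by a free $\Gamma$-set $A$ with finitely many orbits. The family $(\sigma_a)$ is locally finite because the action is proper. \smallskip

Choose, equivariantly in $a$, rational linear forms $\ell_{a,1},\dots,\ell_{a,n}$ that define $\sigma_a$, and put $b_a\coloneqq\min_i\ell_{a,i}$. For a large integer $R$, the open sets
\[
\sigma'_a\coloneqq\{y\in\sigma_a \mid \ell_{a,i}(y)<Rb_a(y)\text{ for all } i\}
\]
still cover $Y_+$. Define $f_{a,i}\coloneqq\min(\ell_{a,i},Rb_a)$ on $\sigma_a$, and $f_{a,i}\coloneqq 0$ elsewhere. These functions give a $\Gamma$-equivariant map
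\[
\Phi\colon Y_+\to\bigoplus_{A\times\{1,\dots,n\}}\R .
\]
It is injective. Indeed, suppose that $y\in\sigma'_a$ and $\Phi(y')=\Phi(y)$. Then $\min_i f_{a,i}(y')=b_a(y)>0$, so $y'\in\sigma_a$ and $b_a(y')=b_a(y)$. Hence $f_{a,i}(y')<Rb_a(y')$, which forces $\ell_{a,i}(y')=\ell_{a,i}(y)$ for all $i$. Thus $y'=y$. \smallskip

{\it Step 2. Subdivision}: Each $\sigma_a$ is a finite union of cones on which $\Phi$ is rational linear. So $Y_+$ is covered by finitely many $\Gamma$-orbits of such cones $\eta$. Each $\Phi(\eta)\cup\{0\}$ is a rational polyhedral cone in a finite-dimensional coordinate subspace. \smallskip

Choose a $\Gamma$-invariant set $\cL$ of rational linear forms, each involving finitely many coordinates, which has finitely many orbits and contains all the coordinates. We can arrange that each $\Phi(\eta)\cup\{0\}$ is defined in its coordinate subspace by inequalities $\ell\geq 0$ with $\ell\in\cL$. Since $A$ is a free $\Gamma$-set, each coordinate occurs in only finitely many forms of $\cL$. Therefore $\cL$ cuts every finite-dimensional coordinate subspace into finitely many polyhedral cones, compatibly with inclusions of such subspaces. Each $\Phi(\eta)\cup\{0\}$ is a finite union of these cones. Their preimages under $\Phi$ form a $\Gamma$-invariant fan on $Y_+$. \smallskip

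Finally, we pass to the barycentric subdivision, taking as the barycenter of a cone the sum of the primitive generators of its rays.
\end{proof}

\subsection{The Tropical Compactification}
We fix a fan $\Sigma$ as in Lemma~\ref{lemma:fan}. Let $\Sigma(1)$ be the set of its rays, and $u_\rho\in N$ the primitive generator of $\delta(\rho)$ for $\rho\in\Sigma(1)$. A point $y\in Y_+$ has coordinates $x_\rho(y)\geq 0$. They are supported on the rays of the smallest cone that contains $y$, and they satisfy $\delta(y)=\sum_\rho x_\rho(y)u_\rho$.

\begin{defn}
Let $\ov Y_+\subset[0,\infty]^{\Sigma(1)}$ be the subspace of points whose support is the set of rays of a cone of $\Sigma$. It contains $Y_+$ as an open subset. We define $\ov Y$ by gluing $Y$ and $\ov Y_+$ along $Y_+$, and we put $O_\rho\coloneqq\{x_\rho>0\}\subset\ov Y_+$.
\end{defn}

\begin{lemma}\label{lemma:Ybar}
The space $\ov Y$ is locally compact and Hausdorff, and $\Gamma$ acts on it properly and cocompactly. An element of $\Gamma$ that fixes a point of $\ov Y$ also fixes a point of $Y$.
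\end{lemma}
\begin{proof}
The functions $\nu$ and $\sum_\rho x_\rho$ on $Y_+$ are positive, homogeneous and $\Gamma$-invariant. So there is a constant $c$ with $c^{-1}\nu\leq\sum_\rho x_\rho\leq c\nu$. It follows that $\nu$ extends continuously to $\ov Y$, with the value $\infty$ outside $Y$. This function separates $Y\setminus Y_+$ from $\ov Y\setminus Y$, so $\ov Y$ is Hausdorff. Local compactness follows from local finiteness of $\Sigma$. \smallskip

Define $r\colon\ov Y\to Y$ by $x_\rho\mapsto\min(x_\rho,1)$ on $\ov Y_+$, and as the identity on $Y\setminus Y_+$. It is the identity on the open set $\{\nu<c^{-1}\}$, so it is continuous. It is also equivariant, and its image lies in $\{\nu\leq cn\}$. For a compact set $Q\subset Y$, the closed set $r^{-1}(Q)$ lies in the union of $Q$ and of the compact sets $\{x\in\ov\sigma\mid\max_\rho x_\rho\geq 1\}$, where $\sigma$ runs over the finitely many cones that meet $Q\cap\{\nu\geq c^{-1}\}$. So $r$ is proper, and the remaining claims follow from the corresponding properties of $Y$.
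\end{proof}

Let $T\coloneqq N\otimes\mathbf G_m$ be the torus over $K$ with cocharacter lattice $N$. The map $\trop\colon T^{\an}\to V$ is given by $\langle m,\trop(z)\rangle=-\log|\chi^m(z)|$. For a toric variety $Z$ with torus $T$, it extends to a proper surjection $\trop\colon Z^{\an}\to Z^{\trop}$ onto the tropical toric variety \cite[\textsection\textsection 2--3]{Payne}. Recall that $Z^{\trop}$ is the union of the spaces $V/\R\eta$ over the cones $\eta$ of the fan of $Z$.

\begin{lemma}\label{lemma:star}
Let $\rho\in\Sigma(1)$.
\begin{enumerate}
\item The images under $\delta$ of the cones that contain $\rho$, together with their faces, form a finite fan in $V$. We denote its toric variety by $Z_\rho$.
\item The map $O_\rho\to Z_\rho^{\trop}$, $x\mapsto\sum_{\rho'}x_{\rho'}u_{\rho'}$, is an open embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we need to see that $\delta$ is injective on the union of the cones that contain $\rho$. Suppose that two distinct points of this union have the same image. Add $s>0$ to the coordinate $x_\rho$ of both and apply $\varphi_{1/s}$. The new points are distinct, they have the same image, and they converge to the same point of $\rho$ as $s\to\infty$. This contradicts local injectivity of $\delta$. \smallskip

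The closure in $Z_\rho^{\trop}$ of a simplicial cone of dimension $k$ is $[0,\infty]^k$, and two such closures meet in the closure of the common face. So the map in (2) is the restriction of a continuous injection of a compact space, hence an embedding. \smallskip

To see that its image is open, take $x\in O_\rho$. Let $\sigma$ be the cone spanned by the support of $x$, and $\eta$ the (possibly zero) face spanned by the rays on which $x$ is infinite. Since $\delta$ is open, the images of the cones $\sigma'\supset\sigma$ cover a neighborhood of the image of $x$ in $V/\R\eta$. The affine open subset of $Z_\rho^{\trop}$ attached to $\eta$ contains $x$ and maps continuously to $V/\R\eta$. Hence every $v\in Z_\rho^{\trop}$ near $x$ can be written as $\sum x'_{\rho'}u_{\rho'}$, with $\rho'$ running over the rays of some $\sigma'\supset\sigma$. Here $x'_{\rho'}$ is non-negative and close to $x_{\rho'}$ for $\rho'\not\subset\eta$, and $x'_{\rho'}\in\R\cup\{\infty\}$ for $\rho'\subset\eta$. The latter coefficients tend to $\infty$ as $v\to x$. So $v$ lies in the image of $O_\rho$ when it is close enough to $x$.
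\end{proof}

\subsection{The Rigid Space $X$}\label{section:X}
We define
\[
\wt X^\circ\coloneqq T^{\an}\times_V Y,
\]
with the analytic structure for which the projection to $T^{\an}$ is a local isomorphism. It is smooth. It is geometrically connected, because $\wt X^\circ_C\to Y$ is a proper surjection with connected fibers. \smallskip

By Lemma~\ref{lemma:star}, $W_\rho\coloneqq\trop^{-1}(O_\rho)$ is an open subspace of $Z_\rho^{\an}$. Over $O_\rho\cap Y$, both $W_\rho$ and $\wt X^\circ$ are identified with $\trop^{-1}(\delta(O_\rho\cap Y))\subset T^{\an}$. Over $O_\rho\cap O_{\rho'}$, both $W_\rho$ and $W_{\rho'}$ are identified with the same open subspace of the toric variety defined by the cones that contain $\rho$ and $\rho'$. All these identifications are the identity on the torus. So they glue to an analytic space with a map
\[
\tau\colon\wt X\to\ov Y .
\]
The group $\Gamma$ acts on $\wt X$ by monomial maps, and $\tau$ is equivariant. \smallskip

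The space $\wt X$ is locally an open subspace of the analytification of a toric variety. So it is geometrically normal and has no boundary, and $\wt X^\circ$ is a dense Zariski open subset. Locally on $\ov Y$, the map $\tau$ is a base change of $\trop$. Therefore Lemma~\ref{lemma:Ybar} shows that $\wt X$ is Hausdorff and that $\Gamma$ acts on it properly and cocompactly. \smallskip

Choose a torsion-free normal subgroup $\Lambda\subset\Gamma$ of finite index, and put $H\coloneqq\Gamma/\Lambda$.

\begin{lemma}
The quotient $X_1\coloneqq\wt X/\Lambda$ is a proper rigid $K$-space.
\end{lemma}
\begin{proof}
The action of $\Lambda$ is free and proper, so $X_1$ is a strictly analytic space locally isomorphic to $\wt X$. It is compact, Hausdorff and without boundary. A good Hausdorff space is separated by \cite[Proposition 1.4.2]{Ber93}, so $X_1$ is proper.
\end{proof}

We now need two general results.

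\begin{thm}\label{thm:quotient}\cite[Theorem 4.3.4, Lemma 4.3.6 and Proposition 5.3.1]{Zav}
Let $Z$ be a separated rigid $K$-space with an action of a finite group $H$. The orbit space $Z/H$, with the sheaf of invariant functions, is a rigid $K$-space, and $Z\to Z/H$ is finite. Its formation commutes with flat base change, in particular with extension of the ground field. If $Z$ is proper, so is $Z/H$.
\end{thm}

\begin{thm}\label{thm:resolution}\cite[\textsection 5.2]{Tem12}
For a reduced quasi-compact rigid $K$-space $Z$, there is a finite sequence of blow-ups $Z'\to Z$ with $Z'$ smooth, which is an isomorphism over the smooth locus of $Z$.
\end{thm}

\begin{defn}
We put $X_2\coloneqq X_1/H$, and we let $\mu\colon X\to X_2$ be a resolution as in Theorem~\ref{thm:resolution}.
\end{defn}

Thus $X$ is smooth and proper of dimension $n$. Let $U\subset X_2$ be the complement of the singular locus, of the image of $\wt X\setminus\wt X^\circ$, and of the images of the fixed loci of those elements of $H$ that act non-trivially on $X_1$. This is a dense Zariski open subset of $X_2$, and we also regard it as one of $X$. Over $U$, the map $X_1\to X_2$ is a finite \'etale Galois covering. We denote by $\wt U\subset\wt X^\circ$ the preimage of $U$. It is the complement of a nowhere dense analytic subset, so $\wt U_C$ is connected. Hence $U$ and $X$ are geometrically connected. \smallskip

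By Lemma~\ref{lemma:Ybar}, the stabilizer of any point of $\wt X$ lies in $\Gamma_f$. So
\[
|\wt X|/\Gamma_f\to|\wt X|/\Gamma=|X_2|
\]
is a topological Galois covering with group $\Gamma/\Gamma_f$. Let $\wh X\to X$ be its pullback. For a $\Gamma/\Gamma_f$-set $S$, we denote by $X_S\to X$ the associated topological covering $(\wh X\times S)/\Gamma$. Its pullback to $\wt U$ is $\wt U\times S$ with the diagonal action of $\Gamma$.

\section{Coverings of $X$}\label{section:coverings}

Our goal here is to show that all topological and all finite \'etale coverings of $X_C$ are of the form $X_{S,C}$. In this section $Y$ is {\it simply connected}. All spaces are base changed to $C$, which we omit from the notation. The plan is to trivialize a covering over $\wt U$, and then to study the resulting action of $\Gamma$ on its fiber.

\subsection{Topological Coverings}

\begin{prop}\label{prop:top}
Let $X'\to X$ be a topological covering. Its pullback to $\wt U$ is equivariantly isomorphic to $\wt U\times S$ for a $\Gamma$-set $S$ on which $\Gamma_f$ acts trivially.
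\end{prop}
\begin{proof}
For $v\in V$, let $\xi_v\in T^{\an}$ be the Gauss point of $\trop^{-1}(v)$. The action of the subgroups $\{|z_i|=1,\ |z_i-1|\leq s\}\subset T^{\an}$, for $0\leq s\leq 1$, gives a strong deformation retraction $(z,s)\mapsto z_s$ of $T^{\an}$ onto the set of Gauss points \cite[\textsection 6.1]{Ber90}. It preserves $\trop$, so it lifts to $\wt X^\circ$. \smallskip

This retraction satisfies $|f(z_s)|\geq|f(z)|$ for every analytic function $f$ on a closed polyannulus containing $z$. So it preserves the complement of any analytic subset, and in particular it preserves $\wt U$. Thus $\wt U$ deformation retracts onto a copy of $Y$, and the pullback of $X'$ is trivial. Since $\wt U$ is connected, $\Gamma$ acts on the pullback through an action on the set $S$ of its components. \smallskip

If $\gamma\in\Gamma$ fixes $y\in Y$, then it fixes the point $(\xi_{\delta(y)},y)\in\wt U$. It acts trivially on the fiber over this point, because the covering comes from $U$. So $\gamma$ acts trivially on $S$.
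\end{proof}

\subsection{Finite \'Etale Coverings}
Let $X'\to X$ be a finite \'etale covering of degree $d$. There is no morphism from $\wt X$ to $X$ in general, so we first explain how to pull $X'$ back.

\begin{lemma}\label{lemma:purity}
Let $Z$ be a connected smooth rigid space, and $g\colon Z\to X_2$ a morphism with $g^{-1}(U)\neq\emptyset$. Then the pullback of $X'|_U$ to $g^{-1}(U)$ extends uniquely to a finite \'etale covering $X'_Z\to Z$.
\end{lemma}
\begin{proof}
Uniqueness holds because $g^{-1}(U)$ is a dense Zariski open subset. So we may assume that $Z$ is a connected affinoid with algebra $A$. Let $Z'$ be the reduced Zariski closure of $g^{-1}(U)$ in $Z\times_{X_2}X$. The map $Z'\to Z$ is proper, and it is an isomorphism over $g^{-1}(U)$. Its fibers have positive dimension only over an analytic subset of codimension at least $2$. Away from this subset it is an isomorphism, since $Z$ is normal. \smallskip

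By Kiehl's finiteness theorem, $\cO(X'\times_X Z')$ is a finite $A$-algebra. It is reduced and torsion-free, it is \'etale in codimension $1$, and it defines the given covering over $g^{-1}(U)$. Its normalization is finite \'etale over $A$ by Zariski--Nagata purity \cite[Exp.~X, Th\'eor\`eme 3.1]{SGA1}.
\end{proof}

By uniqueness, the coverings $X'_Z$ are compatible with pullback along morphisms between such spaces $Z$. In particular, we obtain a $\Gamma$-equivariant finite \'etale covering $X'^\circ\to\wt X^\circ$.

\begin{prop}\label{prop:trivial}
The covering $X'^\circ\to\wt X^\circ$ is trivial.
\end{prop}
\begin{proof}
{\it Step 1. Polydiscs in $\wt X$}: Let $(\Omega,j)$ be a chart. Call a $\Z$-basis $e=(e_1,\dots,e_n)$ of $N$ {\it adapted} to it if the cone $\eta_e\coloneqq\sum_i\R_{\geq 0}e_i$ satisfies $\eta_e\setminus\{0\}\subset\Omega$, and $j(\eta_e\setminus\{0\})$ lies in the interior of an $n$-dimensional cone $\sigma\in\Sigma$. Adapted bases exist, because $Y_+$ is dense and every non-empty open cone in $V$ contains a basis of $N$. \smallskip

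Fix an adapted basis, and let $z_1,\dots,z_n$ be the dual coordinates on $T$. For $v=\sum_i v_ie_i\in\Omega$ with all $v_i\in\log|C^\times|$, consider the closed polydisc
\[
P(v)\coloneqq\{|z_i|\leq\exp(-v_i)\}\subset\mathbf A^{n,\an}.
\]
Since $\Omega$ is a convex cone, $v+\eta_e\subset\Omega$. So $j$ embeds $P(v)\cap T^{\an}=\trop^{-1}(v+\eta_e)$ into $\wt X^\circ$. We claim that this embedding extends to a morphism $P(v)\to\wt X$. \smallskip

Let $\rho$ be a ray of $\sigma$. The inclusion of $\eta_e$ into the cone spanned by $\delta(\sigma)$ gives a toric morphism $\mathbf A^n\to Z_\rho$. It sends the coordinate hyperplanes to the torus-fixed point attached to $\sigma$, which lies in $W_\rho$. If $w\in v+\eta_e$ is large, then its direction is close to $\eta_e$, and so $j(w)$ lies in the interior of $\sigma$. Therefore, for small $\varepsilon>0$, the toric morphism sends $P(v)\cap\{|z_1\cdots z_n|<\varepsilon\}$ into $W_\rho$, and it agrees with the above embedding on the torus. This proves the claim. \smallskip

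{\it Step 2. Every point is deep inside a polydisc}: Put $\mathbf 1_e\coloneqq e_1+\dots+e_n$. Every point of $Y$ has a neighborhood $O$, a chart with $O\subset j(\Omega)$, and an adapted basis, such that $\delta(O)-\epsilon\mathbf 1_e\subset\Omega$ for all sufficiently small $\epsilon>0$. Translates of these data by $\Gamma$ have the same property. Since $\{\nu\leq 1\}/\Gamma$ is compact, one value of $\epsilon$ works for all points of $\{\nu\leq 1\}$. \smallskip

Now take any $y\in Y$ and any $t>\nu(y)$. We apply the above to $\varphi_{1/t}(y)$ and rescale. This gives a chart with $y\in j(\Omega)$ and an adapted basis, both depending on $t$, such that
\begin{equation}\label{eqn:deep}
\delta(y)-t\epsilon\mathbf 1_e\in\Omega .
\end{equation}

{\it Step 3. Local triviality over $Y$}: Choose $r\in|C^\times|$ smaller than the constant $r_d$ of Proposition~\ref{prop:polydisc}, and choose $t>\nu(y)$ with $t\epsilon>1-\log r$. By (\ref{eqn:deep}), there is $v\in\Omega$ whose coordinates lie in $\log|C^\times|$ and differ from those of $\delta(y)-t\epsilon\mathbf 1_e$ by less than $1$. \smallskip

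By Step~1 and Lemma~\ref{lemma:purity}, the pullback of $X'^\circ$ to $P(v)\cap T^{\an}$ extends to a finite \'etale covering of $P(v)$ of degree $d$. By Proposition~\ref{prop:polydisc}, it is trivial over $P(v')$, where $v'=v-(\log r)\mathbf 1_e$. The point $\delta(y)$ lies in the interior of $v'+\eta_e$. Hence $X'^\circ$ is trivial over $\tau^{-1}(O)$ for some open neighborhood $O$ of $y$. \smallskip

{\it Step 4. Conclusion}: The space $\tau^{-1}(O)$ is connected for any connected open $O\subset Y$. So the sections of $X'^\circ$ over the sets $\tau^{-1}(O)$ form a locally constant sheaf on $Y$ whose stalks have $d$ elements. This sheaf is constant because $Y$ is simply connected.
\end{proof}

Thus $X'^\circ\simeq\wt X^\circ\times S$ for a finite $\Gamma$-set $S$.

\begin{lemma}\label{lemma:torsion}
The subgroup $\Gamma_f$ acts trivially on $S$.
\end{lemma}
\begin{proof}
Suppose that $\gamma\in\Gamma$ fixes $y\in Y$. Then $\gamma$ has finite order $m$. Choose a $\gamma$-stable neighborhood $O$ of $y$ on which $\delta$ is injective. We use it to identify $\tau^{-1}(O)$ equivariantly with $\trop^{-1}(\delta(O))\subset T^{\an}$. Since $\delta(y)\in V^\gamma$ and $N^\gamma\otimes\log|C^\times|$ is dense in $V^\gamma$, this open set contains a point $z\in N^\gamma\otimes C^\times$. It is fixed by $\gamma$. \smallskip

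The points $z\exp(w)$, for small $w\in N\otimes C$, fill a polydisc around $z$. So we can choose an arbitrarily small $w$ with $z\exp(w)\in\wt U$. Let $\zeta\in C$ be a primitive $m$-th root of unity, and write $w=\sum_{a=0}^{m-1}w_a$ with $\gamma w_a=\zeta^aw_a$. Let $D$ be the closed unit disc. The morphism
\[
D\to\wt X^\circ,\qquad s\mapsto z\exp\Big(\sum_a s^aw_a\Big)
\]
intertwines multiplication by $\zeta$ with $\gamma$, and it sends $1$ into $\wt U$. So it induces a morphism from the disc $D/\langle\zeta\rangle$ to $X_2$ whose image meets $U$. \smallskip

By Lemma~\ref{lemma:purity}, the equivariant covering $D\times S\to D$ is the pullback of a finite \'etale covering of $D/\langle\zeta\rangle$. Hence $\zeta$ acts trivially on its fiber over $0$. This means that $\gamma$ acts trivially on $S$.
\end{proof}

\subsection{The Fundamental Groups}

\begin{thm}\label{thm:coverings}
Let $Y$ be a simply connected radial $\Gamma$-manifold, and $X$ the smooth proper rigid space of Section~\ref{section:X}. Put $G\coloneqq\Gamma/\Gamma_f$. The functor $S\mapsto X_{S,C}$ is an equivalence:
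\begin{enumerate}
\item from $G$-sets to topological coverings of $X_C$;
\item from finite $G$-sets to finite \'etale coverings of $X_C$.
\end{enumerate}
In particular, $\pi_1^{\et}(X_C)\simeq\wh G$ and $\pi_1^{\mathrm{temp}}(X_C)\simeq\pi_1^{\mathrm{top}}(X_C)\simeq G$.
\end{thm}
\begin{proof}
For coverings of either kind, restriction from $X$ to $U$ is fully faithful. Pullback from $U$ to $\Gamma$-equivariant coverings of $\wt U$ is fully faithful as well. For topological coverings this holds because $|U|=|\wt U|/\Gamma$. For finite \'etale coverings it is descent along the topological covering $\wt U\to\wt U/\Lambda$ and along the Galois covering $\wt U/\Lambda\to U$. \smallskip

The covering $X_S$ pulls back to $\wt U\times S$, and $\wt U$ is connected. So both functors are fully faithful. The first one is essentially surjective by Proposition~\ref{prop:top}, and the second one by Proposition~\ref{prop:trivial} and Lemma~\ref{lemma:torsion}. \smallskip

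A tempered covering is an \'etale covering space that becomes topological over some finite \'etale covering. We have shown that every finite \'etale covering is topological. Therefore so is every tempered covering, and $\pi_1^{\mathrm{temp}}=\pi_1^{\mathrm{top}}$.
\end{proof}

\section{A Radial Manifold for the Dodecahedron Group}\label{section:example}

It remains to produce radial manifolds with prescribed $\Gamma/\Gamma_f$. We first set up an integral representation of a product of four reflection groups. We then find a slice in it, and obtain $Y$ by spreading the slice out under the group action.

\subsection{The Arithmetic Data}
Let $F\coloneqq\Q(\omega)$ with $\omega=(1+\sqrt5)/2$. A subscript $\R$ denotes extension of scalars along the embedding of $F$ for which $\omega>0$. Consider $E\coloneqq F^4$ with the quadratic form
\[
q(x)=\langle x,x\rangle=\tfrac12\left(x_1^2+x_2^2+x_3^2-\omega x_0^2\right).
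\]
It has signature $(3,1)$ on $E_\R$, and it is positive definite at the other embedding of $F$. The hyperbolic space is $\HH\coloneqq\{c\in E_\R\mid q(c)=-1,\ c_0>0\}$. \smallskip

Let $\cA\subset E$ consist of the twelve vectors with $x_0=1$ and $(x_1,x_2,x_3)$ a cyclic permutation of $(0,\pm1,\pm\omega)$. Then $q(a)=1$ for $a\in\cA$, and $\langle a,a'\rangle\in\{0,-\omega,-\omega^2\}$ for $a\neq a'$. These vectors are the unit normals to the faces of a compact right-angled dodecahedron in $\HH$. The reflections in them generate a group $\Gamma_{12}$ that acts properly and cocompactly on $\HH$. For a subgroup $\Gamma'\subset\Gamma_{12}$, we denote by $\Tor\Gamma'$ the subgroup generated by its elements of finite order.

\begin{thm}\label{thm:PP}\cite[Theorem 1.4]{PP}
For every finitely presented group $G$, there is a subgroup $\Gamma'\subset\Gamma_{12}$ of finite index with $\pi_1(\HH/\Gamma')\simeq G$. Equivalently, by \cite{Armstrong}, $\Gamma'/\Tor\Gamma'\simeq G$.
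\end{thm}

Let $\Cl$ be the Clifford algebra of $(E,q)$, so $a^2=1$ for $a\in\cA$. Its even part $B$ is a quaternion algebra over a quadratic extension $F'$ of $F$, and we write $B_0\subset B$ for the elements of reduced trace zero. Conjugation by a vector $a$ with $q(a)=1$ induces the non-trivial automorphism of $F'/F$. \smallskip

Let $P\subset\Cl_\R^\times$ be the group generated by the vectors $a\in E_\R$ with $q(a)=1$, and $\Pi\subset P$ the subgroup generated by $\cA$. The group $P$ acts on $E_\R$, with $a$ acting as the reflection in $a$. We fix $a_0\in\cA$ and recall the standard description of these objects:
\begin{itemize}
\item There is an isomorphism $B_\R\simeq\mathrm{Mat}_2(\C)$ under which conjugation by $a_0$ is entrywise complex conjugation, and $P=\SL_2(\C)\rtimes\langle a_0\rangle$.
\item As a representation of $P$, $E_\R$ is the space $\Herm_2$ of Hermitian matrices, with $g\cdot h=ghg^*$ and $a_0\cdot h=\ov h$.
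\item The map from $P$ to the isometry group of $\HH$ is surjective with kernel $\pm1$. So $\Pi$ is discrete and cocompact in $P$.
\item All vectors with $q(a)=1$ are conjugate under $\SL_2(\C)$.
\end{itemize}

We put $\theta\coloneqq(a_0,a_0,a_0)$ and define
\[
\cG\coloneqq\SL_2(\C)^3\rtimes\langle\theta\rangle\subset P^3,\qquad\Gamma_0\coloneqq\cG\cap\Pi^3 .
\]
In other words, we only keep the triples whose three entries have the same parity.

\begin{lemma}\label{lemma:Gamma0}
The group $\Gamma_0$ is discrete and cocompact in $\cG$, and it is generated by finitely many $\cG$-conjugates of $\theta$.
\end{lemma}
\begin{proof}
The first claim holds because $\cG$ has finite index in $P^3$. Every triple in $\cA^3$ is conjugate to $\theta$. The group generated by these triples contains $(a,b,c)(a',b,c)=(aa',1,1)$, and the analogous elements for the other two factors. So it contains all even triples in $\Pi^3$. It also contains $\theta$, so it is equal to $\Gamma_0$.
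\end{proof}

We let $(\gamma,(w_1,w_2,w_3))\in\Gamma_{12}\times\Gamma_0$ act on the $F$-vector space
\[
\mathbf V\coloneqq(B\otimes_{F'}B_0)\oplus(E\otimes_FE)
\]
by the formulas
\[
x\otimes y\mapsto w_1xw_2^{-1}\otimes w_3yw_3^{-1},\qquad e\otimes e'\mapsto\gamma e\otimes(w_1\cdot e').
\]
The first formula is well defined because the $w_i$ have the same parity, so that both factors are semilinear for the same automorphism of $F'$. We have $\dim_F\mathbf V=24+16=40$.

\begin{lemma}\label{lemma:lattice}
There is a $(\Gamma_{12}\times\Gamma_0)$-stable lattice $N\subset\mathbf V$ of rank $80$. It satisfies $N\otimes\R=\mathbf V_\R\oplus W$, where $W$ has dimension $40$ and carries an invariant Euclidean norm.
\end{lemma}
\begin{proof}
We have $aa'+a'a=2\langle a,a'\rangle\in\Z[\omega]$ for $a,a'\in\cA$. Hence the $\Z[\omega]$-span of $\cA$ is a lattice in $E$ that is stable under the reflections, and the $\Z[\omega]$-algebra generated by $\cA$ is an order in $\Cl$ that contains $\Pi$. We intersect this order with $B$ and $B_0$, and take for $N$ the sum of the images of the corresponding tensor products. \smallskip

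The space $W$ is the extension of scalars of $\mathbf V$ along the other embedding of $F$. There $q$ is positive definite, so $\Gamma_{12}$ and $\Pi$ lie in compact groups that act continuously.
\end{proof}

The action of $\Gamma_0$ on $\mathbf V_\R$ extends to $\cG$, and
\[
\mathbf V_\R\simeq M\oplus(E_\R\otimes_\R\Herm_2),\qquad M\coloneqq\C^2\otimes_\C\C^2\otimes_\C\Sym^2\C^2 .
\]
Here the three copies of $\SL_2(\C)$ act on the three factors of $M$, and $\theta$ acts on $M$ by conjugating the coordinates. The group $\cG$ acts on $\Herm_2$ through its first component, and $\Gamma_{12}$ acts only on the factor $E_\R$.

\subsection{The Slice}
Let $\epsilon_0,\epsilon_1$ be the standard basis of $\C^2$. The space $M$ has the basis
\[
m_{ijk}\coloneqq\epsilon_i\otimes\epsilon_j\otimes\epsilon_0^{2-k}\epsilon_1^k,\qquad i,j\in\{0,1\},\quad k\in\{0,1,2\}.
\]
We single out the following vectors and subspaces:
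\begin{align*}
m&\coloneqq m_{001}+m_{110}, & M'&\coloneqq\C m_{111}\oplus\C m_{102}\oplus\C m_{012}\oplus\C m_{112},\\
h_0&\coloneqq\diag(1,0)\in\Herm_2, & H'&\coloneqq\{h\in\Herm_2\mid h\text{ has top left entry }0\}.
\end{align*}
We write $d(a)\coloneqq\diag(a,a^{-1})$. For $t>0$ and $a\in\C^\times$, define elements of $\cG$ by
\[
\lambda(t)\coloneqq\big(d(\sqrt t),d(\sqrt t),d(t)\big),\qquad s(a)\coloneqq\big(d(a),d(a^{-1}),1\big).
\]
Let $\cK\subset\cG$ be the compact group generated by $\theta$ and the $s(a)$ with $|a|=1$. It commutes with all $\lambda(t)$. Finally, we put $\kappa\coloneqq M'\oplus(E_\R\otimes H')$.

\begin{lemma}\label{lemma:slice}
\begin{enumerate}
\item\label{slice-1} We have $\lambda(t)m=tm$ and $\lambda(t)h_0=th_0$. Moreover, $\kappa=\kappa_1\oplus\dots\oplus\kappa_4$, where $t\lambda(t)^{-1}$ acts on $\kappa_i$ as $t^i$.
\item\label{slice-2} We have $s(a)m=m$ and $s(a)h_0=|a|^2h_0$. The group $\cK$ fixes $m$ and $h_0$, and it preserves each $\kappa_i$.
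\item\label{slice-3} We have $M=(\mathfrak{sl}_2(\C)^3\cdot m)\oplus M'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The elements $\lambda(t)$ and $s(a)$ multiply $m_{ijk}$ by $t^{3-i-j-2k}$ and $a^{2(j-i)}$ respectively. So $\lambda$ has weight $1$ on $m$, and weights $-1,-2,-2,-3$ on $M'$. It has weight $1$ on $h_0$, and weights $0,0,-1$ on $H'$. The first two claims follow. \smallskip

The three raising operators send $m$ to $m_{010}$, $m_{100}$ and $m_{000}$. The diagonal subalgebra sends $m$ onto $\C m_{001}\oplus\C m_{110}$. The three lowering operators send $m$ to $m_{101}$, $m_{011}$ and $m_{002}+2m_{111}$. These eight vectors, together with the four that span $M'$, form a basis of $M$.
\end{proof}

\begin{rmk}
The point of Lemma~\ref{lemma:slice} is that there are two one-parameter groups with different roles. The group $\lambda$ accounts for simultaneous dilation of $m$ and $h_0$. The group $s$ fixes $m$, so it is still available to rescale $h_0$ alone. This is what allows us to attach to $h_0$ the whole cone over $\HH$ without creating an end at its vertex.
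\end{rmk}

\begin{thm}\label{thm:example}
Let $\Gamma'\subset\Gamma_{12}$ be a subgroup of finite index, and $\Gamma\coloneqq\Gamma'\times\Gamma_0$. Then there is a simply connected radial $\Gamma$-manifold $Y$ for the lattice $N$ of Lemma~\ref{lemma:lattice}, and $\Gamma/\Gamma_f\simeq\Gamma'/\Tor\Gamma'$.
\end{thm}
\begin{proof}
The group $\Gamma$ is finitely generated and linear in characteristic $0$. So it has a torsion-free subgroup of finite index by Selberg's lemma. \smallskip

{\it Step 1. The manifold}: We define
\[
Y\coloneqq(\cG\times_{\cK}\kappa)\times\HH\times W,
\]
and we write its points as $([g,k],c,w)$. An element $(\gamma,\gamma_0)\in\Gamma$ sends this point to $([\gamma_0g,\gamma k],\gamma c,(\gamma,\gamma_0)w)$. \smallskip

Thus $Y$ is a $\Gamma$-equivariant vector bundle over $(\cG/\cK)\times\HH$. The action on this base is proper and cocompact by Lemma~\ref{lemma:Gamma0}, so the action on $Y$ is proper. The space $\cG/\cK$ is the quotient of $\SL_2(\C)^3$ by a circle, so $Y$ is connected and simply connected. Its dimension is $17+20+3+40=80$. \smallskip

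{\it Step 2. The maps $\delta$ and $\varphi_t$}: We put
\begin{align*}
\delta([g,k],c,w)&\coloneqq\big(g\cdot(m+c\otimes h_0+k),\,w\big),\\
\varphi_t([g,k],c,w)&\coloneqq\big([g\lambda(t),\,t\lambda(t)^{-1}k],\,c,\,tw\big).
\end{align*}
Both are well defined by Lemma~\ref{lemma:slice}(\ref{slice-2}), and both commute with $\Gamma$. The map $\delta$ omits $0$ because $m\notin M'$. Lemma~\ref{lemma:slice}(\ref{slice-1}) gives $\delta\circ\varphi_t=t\delta$. \smallskip

{\it Step 3. The map $\delta$ is a local diffeomorphism}: The dimensions agree, so it suffices to show that the differential is surjective. The map $\delta$ is the product of the identity of $W$ and a $\cG$-equivariant map to $\mathbf V_\R$. We may therefore ignore $W$ and assume that $g=1$. \smallskip

Suppose first that $k=0$. Varying $k$ and $c$ shows that the image of the differential contains $\kappa$ and $c^\perp\otimes h_0$. Varying $g$ along $s(\R_{>0})$ shows that it contains $c\otimes h_0$, by Lemma~\ref{lemma:slice}(\ref{slice-2}). So it contains $M'\oplus(E_\R\otimes\Herm_2)$. By Lemma~\ref{lemma:slice}(\ref{slice-3}), it is everything. \smallskip

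For a fixed $c$, the set of $k$ at which the differential is surjective is thus an open neighborhood of $0$. It is stable under $k\mapsto t\lambda(t)^{-1}k$, by $\cG$-equivariance and the identity $\delta\circ\varphi_t=t\delta$. These maps contract $\kappa$ to $0$ as $t\to0$, so the set is all of $\kappa$. \smallskip

{\it Step 4. The function $\nu$}: For $c\in\HH$, the form $q+2\langle c,\cdot\rangle^2$ on $E_\R$ is positive definite. We tensor it with the trace form on $H'$, and we add the Hermitian form on $M'$ for which the $m_{ijk}$ are orthonormal. This gives a $\cK$-invariant norm $\|\cdot\|_c$ on $\kappa$ with $\|\gamma k\|_{\gamma c}=\|k\|_c$ for $\gamma\in\Gamma'$. Write $k=\sum_i k_i$ with $k_i\in\kappa_i$, and define
\[
\nu([g,k],c,w)\coloneqq\|w\|+\sum_{i=1}^4\|k_i\|_c^{1/i}.
\]
This function is continuous and $\Gamma$-invariant, and $\nu\circ\varphi_t=t\nu$. It vanishes exactly on the zero section, so $Y_+$ is dense. The set $\{\nu\leq1\}$ is proper over $(\cG/\cK)\times\HH$, so its quotient by $\Gamma$ is compact. Therefore $Y$ is a radial $\Gamma$-manifold. \smallskip

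{\it Step 5. The subgroup $\Gamma_f$}: An element $g\theta g^{-1}\in\Gamma_0$ fixes $([g,0],c,0)$ for every $c$. So $\Gamma_0\subset\Gamma_f$ by Lemma~\ref{lemma:Gamma0}. An element of finite order in $\Gamma'$ fixes some $c\in\HH$, and hence it fixes $([1,0],c,0)$. Conversely, any element with a fixed point has finite order, since the action is proper. We conclude that $\Gamma_f=\Tor\Gamma'\times\Gamma_0$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{thm}\label{thm:main}
Let $G$ be a finitely presented group and $n\geq80$. There is a smooth, proper, geometrically connected rigid $K$-space $X$ of dimension $n$ such that every finite \'etale covering of $X_C$ is topological and defined over $K$, and
\[
\pi_1^{\et}(X_C)\simeq\wh G,\qquad\pi_1^{\mathrm{temp}}(X_C)\simeq\pi_1^{\mathrm{top}}(X_C)\simeq G .
\]
\end{thm}
\begin{proof}
Choose $\Gamma'$ as in Theorem~\ref{thm:PP}. Theorem~\ref{thm:example} gives a simply connected radial $\Gamma$-manifold of dimension $80$ with $\Gamma/\Gamma_f\simeq G$. To obtain one of dimension $n$, add a trivial summand $\Z^{n-80}$ to $N$ and $\R^{n-80}$ to $W$; the proof of Theorem~\ref{thm:example} is unchanged. Now apply Theorem~\ref{thm:coverings}. The coverings $X_S$ are defined over $K$ by construction.
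\end{proof}

\appendix

\section{Finite \'Etale Coverings of Polydiscs}\label{appendix}

For the one-dimensional disc, the result of this appendix is due to Dwork--Robba \cite{DR} and L\"utkebohmert \cite{Lut}. We need it in any dimension and over an arbitrary $C$, so we include a proof.

\subsection{Bounded Derivations}

\begin{lemma}\label{lemma:derivation}
Let $L$ be a complete valued extension of $C$, and $\partial$ a derivation of $L$ with $|\partial x|\leq|x|$ for all $x\in L$. Let $L'/L$ be an extension of degree at most $d$. Then the extension of $\partial$ to $L'$ satisfies $|\partial x|\leq|d!|^{-2}|x|$ for all $x\in L'$.
\end{lemma}
\begin{proof}
After passing to the Galois closure, we may assume that $L'/L$ is Galois of degree dividing $d!$. The inertia subgroup is solvable. So $L'/L$ is an unramified extension followed by a tower of cyclic extensions of prime degree. We follow the operator norm $\|\partial\|$ along this tower. \smallskip

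An unramified extension has an orthonormal basis $1,y,\dots,y^{f-1}$, where the minimal polynomial $g$ of $y$ has integral coefficients and $|g'(y)|=1$. Differentiating the equation $g(y)=0$ gives $|\partial y|\leq\|\partial\|$. So the norm of $\partial$ does not increase. \smallskip

A cyclic extension of prime degree $\ell$ is generated by an element $y$ such that $x=y^\ell$ lies in the smaller field, because $C$ contains all roots of unity. Write an element of the extension as $z=\sum_{i<\ell}a_iy^i$. Averaging over the Galois group, which acts by isometries, gives $|a_iy^i|\leq|\ell|^{-1}|z|$. Moreover, for $a_i\neq0$,
\[
\partial(a_iy^i)=\Big(\frac{\partial a_i}{a_i}+\frac{i\,\partial x}{\ell x}\Big)a_iy^i .
\]
So the norm of $\partial$ is multiplied by at most $|\ell|^{-2}$. The product of the primes $\ell$ in the tower divides $d!$, and the lemma follows.
\end{proof}

\subsection{The Splitting Radius}
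Put $\varpi\coloneqq\inf_{k\geq1}|k!|^{1/k}$. This number equals $|p|^{1/(p-1)}$ if the residue characteristic is $p>0$, and it equals $1$ otherwise.

\begin{prop}\label{prop:polydisc}
Let $r_d\coloneqq\varpi\,|d!|^2$, and let $r\in|C^\times|$ satisfy $r<r_d$. Every finite \'etale covering of degree $d$ of the closed unit polydisc over $C$ is trivial over the polydisc $\{|z_i|\leq r\}$.
\end{prop}
\begin{proof}
Let $B$ be a finite \'etale algebra of degree $d$ over $A\coloneqq C\langle z_1,\dots,z_n\rangle$. Let $L$ be the completion of the fraction field of $A$ for the Gauss norm. The derivations $\partial_i=\partial/\partial z_i$ extend to $B$. They also extend to $L$, where they have norm at most $1$. \smallskip

The algebra $B\otimes_AL$ is a product of fields of degree at most $d$ over $L$. Let $\|b\|$ be the maximum of the absolute values of $b\in B$ in these fields. Lemma~\ref{lemma:derivation} gives $\|\partial^\alpha b\|\leq|d!|^{-2|\alpha|}\|b\|$ for every multi-index $\alpha$. \smallskip

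If $a_1,\dots,a_d\in A$ are the coefficients of the characteristic polynomial of $b$, then $\|b\|=\max_i|a_i|^{1/i}$. Hence $|b(y)|\leq\|b\|$ for each of the $d$ points $y$ over the origin. Since $|\alpha!|\geq\varpi^{|\alpha|}$, the Taylor series
\[
\sum_\alpha(\partial^\alpha b)(y)\,\frac{z^\alpha}{\alpha!}
\]
converges on $\{|z_i|\leq r\}$. By the Leibniz rule, it defines an $A$-algebra homomorphism from $B$ to the ring of functions on this polydisc, that is, a section of the covering through $y$. These $d$ distinct sections trivialize the covering.
\end{proof}

\end{document}
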